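\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\supp}{supp}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hh}{\mathscr{H}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Xx}{\mathscr{X}}
\newcommand{\Zz}{\mathfrak{Z}}
\newcommand{\bu}{\bullet}

\title[The derived Bernstein centre modulo $\ell$]
{The derived Bernstein centre and the blocks of $\ell$-modular representations of a reductive $p$-adic group}
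\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 20J06, 20C20}
\keywords{Bernstein centre, block, Brauer homomorphism, extension, support variety}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field of residue characteristic $p$, and let $\ell\ne p$ be a prime. We prove that, in bounded depth, the derived Bernstein centre of $G$ over $\overline{\mathbb F}_\ell$ is a finitely generated algebra, over which the extension modules between finitely generated representations are finite. We determine its spectrum in terms of the blocks of the centralizers of the elementary abelian $\ell$-subgroups of $G$. This gives the rate of growth of the extension spaces in every block of representations of finite length. It also shows that a block which does not come from the centralizer of an element of order $\ell$ corresponds to a single supercuspidal support, as in the complex case. For the inner forms of $\GL_n$, we compute the rate of growth from the supercuspidal support.
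\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $F$ be a non-archimedean local field of residue characteristic $p$, and let $G$ be the group of $F$-points of a connected reductive group. Two classical facts govern the extensions between smooth complex representations of $G$ of finite length. The blocks of this category are indexed by the cuspidal supports, which are the points of the Bernstein centre \cite{Be,Cas}. The extension spaces vanish in degrees larger than the split rank of $G$.

\subsection{}
Both facts fail over $k=\overline{\mathbb F}_\ell$, where $\ell\neq p$. A cuspidal representation need not be supercuspidal, and an irreducible representation can have several supercuspidal supports \cite{Du,Da18}. For an inner form $\GL_m(D)$ of $\GL_n(F)$ the supercuspidal support is unique, but Drevon and S\'echerre \cite{DS} found that a block can contain several supports. They classified the blocks of these groups, and determined the irreducible representations having a non-split extension with a supercuspidal one. As for the second fact, as soon as $G$ has an element of order $\ell$, there are extensions in infinitely many degrees.

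For an arbitrary $G$, the finiteness theorem of Dat, Helm, Kurinczuk and Moss \cite{DHKM} implies that the blocks are still the points of the Bernstein centre. It does not tell which blocks differ from the complex ones, nor how the higher extension spaces behave. We show that, for every $G$ and every $\ell\ne p$, both questions are controlled by the centralizers of the finite $\ell$-subgroups of $G$.

\subsection{}
Fix an integer $r\geqslant0$, and let $\Hh_r$ be the part of depth $\leqslant r$ of $C_c^\infty(G,k)$. The \emph{derived Bernstein centre} is the graded-commutative algebra
\[
\Zz^*_r=\Ext^*_{G\times G}(\Hh_r,\Hh_r).
\]
Its component of degree $0$ is the usual centre. Our first result (Theorem \ref{fg}) extends the theorem of \cite{DHKM}, over $k$, to all degrees.

\begin{theo}
The $k$-algebra $\Zz_r^*$ is finitely generated. If $V$, $W$ are finitely generated representations of depth $\leqslant r$, then $\Ext^*_G(V,W)$ is a finitely generated $\Zz_r^*$-module.
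\end{theo}

In particular, the derived Hecke algebra $\Ext^*_G(k[G/K],k[G/K])$ of a compact open subgroup $K$ (see \cite{Ve}) is finite over a finitely generated central subalgebra. If $V$ has finite length, the series $\sum_n\dim\Ext^n_G(V,V)t^n$ is a rational function. The order of its pole at $t=1$ is called the \emph{complexity} of $V$.

\subsection{}
Let $E$ be an elementary abelian $\ell$-subgroup of $G$, with centralizer $C$. Restricting functions from $G$ to $C$ gives a homomorphism between the two Bernstein centres, hence a map from the blocks of $C$ to those of $G$, which we call the \emph{Brauer transfer}. If a block $c$ of $C$ is sent to $b$, we say that $(E,c)$ is a \emph{Brauer pair} of $b$. Let $\Vv_E^+$ be the set of vectors of $E\otimes_{\mathbb F_\ell}k$ which lie in no proper $\mathbb F_\ell$-rational subspace. Let $\Zz(G)$ be the Bernstein centre, and let $\mathcal S(G)$ be the union, over all $r$, of the maximal spectra of the $\Zz_r^*$. Our main result is the following (Theorem \ref{main}).

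\begin{theo}\label{mainintro}
There is a canonical bijection between $\mathcal S(G)$ and the set of $G$-conjugacy classes of triples $(E,c,x)$, where $E$ is an elementary abelian $\ell$-subgroup of $G$, $c$ is a block of its centralizer, and $x\in\Vv_E^+$. The restriction to $\Zz(G)$ of the point $(E,c,x)$ is the Brauer transfer of $c$.
\end{theo}

This has no counterpart in degree $0$. Unlike what happens for finite groups, the maximal Brauer pairs of a block need not be conjugate (Remark \ref{sl2}), and it is the classes of positive degree that tell them apart. The key step, Theorem \ref{slice}, is a statement on arbitrary representations: after completion at $x$, restriction identifies $\Ext_G^*(V,W)$ with $\Ext^*_C(V,W)$.

\subsection{}
We deduce the following result on blocks (Theorems \ref{growth} and \ref{regular}).

\begin{theo}
Let $b$ be a block of representations of finite length of $G$.
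\begin{enumerate}
\item The largest complexity of a representation in $b$ is the largest rank of a group $E$ occurring in a Brauer pair of $b$.
\item The representations in $b$ all have finite projective dimension if and only if $b$ is not the Brauer transfer of a block of the centralizer of an element of order $\ell$.
\item In that case, the irreducible representations in $b$ are those with a given cuspidal support. This support is supercuspidal, and it is their only supercuspidal support.
\end{enumerate}
\end{theo}

Thus the phenomena found in \cite{Du,Da18,DS} occur only in blocks which come from the centralizer of an element of order $\ell$.

\subsection{}
Suppose that $G=\GL_m(D)$. To a supercuspidal representation $\rho$ is attached a \emph{cycle} $\rho+\rho\nu_\rho+\dots+\rho\nu_\rho^{o(\rho)-1}$ (see \ref{cycles}). The \emph{weight} of a block is the largest number of cycles whose sum is contained in one of its supercuspidal supports. We prove the following (Theorem \ref{weight}).

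\begin{theo}
The largest complexity of a representation in a block of $\GL_m(D)$ is the weight of that block.
\end{theo}

For $\GL_n(F)$, Theorem \ref{mainintro} identifies $\mathcal S(G)$ with the set of semisimple Weil--Deligne representations of dimension $n$ over $k$ whose monodromy operator is not required to be nilpotent (Corollary \ref{deligne}). Such objects were introduced by Kurinczuk and Matringe \cite{KM} in the study of local constants.

\subsection{}
For finite groups, the models of these results are the theorems of Evens \cite{Ev}, Quillen \cite{Qu}, Alperin--Brou\'e \cite{AB} and Alperin--Evens \cite{AE}, and their versions for blocks and Hochschild cohomology \cite{Li,PW}. Supports defined by Hochschild cohomology go back to \cite{SnS}. Passing to an infinite group through its action on a contractible complex is Quillen's method, and the role of centralizers is familiar from the cohomology of discrete and profinite groups \cite{He}. For $p$-adic groups and an automorphism of order $\ell$, the Brauer homomorphism was introduced on Hecke algebras by Treumann and Venkatesh \cite{TV}, and on Bernstein centres by Feng \cite{Fe}. See \cite{CF} for recent applications of these ideas to Langlands parameters. Generators of the derived unipotent block of $\GL_n(F)$ were constructed by Berry \cite{Ber}.

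We describe the points of the derived centre, not its nilpotent elements, and we compute the complexity of a block, not that of each of its irreducible representations. We do not compare the Brauer transfer with Langlands functoriality.

\section{Notation}

\subsection{}
We keep $F$, $p$, $\ell$, $k$ and $G$ as above. We write $q$ for the order of the residue field of $F$, and fix a square root of $q$ in $k$. Normalized parabolic induction and restriction are written $i_P$ and $r_P$.

Let $\Gamma$ be a locally profinite group with an open pro-$p$-subgroup. We write $\Rep(\Gamma)$ for the category of its smooth $k$-representations, $\rep(\Gamma)$ for the subcategory of those of finite length, and $D(\Gamma)$ for the bounded derived category of $\Rep(\Gamma)$. A \emph{block} of $\Gamma$ is an indecomposable summand of $\rep(\Gamma)$. A \emph{thick} subcategory of $D(\Gamma)$ is a triangulated subcategory stable under direct summands.

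If $L$ is an open subgroup, $\ind_L^\Gamma$ is compact induction and $k[\Gamma/L]=\ind_L^\Gamma k$. The $k[\Gamma/U]$, for $U$ open and pro-$p$, are projective generators. By Mackey's formula, restriction to a closed subgroup preserves projectives.

We put $H^*(\Gamma,V)=\Ext^*_\Gamma(k,V)$ and $H^*(\Gamma)=H^*(\Gamma,k)$. By tensor product, a class $f\in H^n(\Gamma)$ gives a morphism $V\to V[n]$ for each $V\in D(\Gamma)$. This action is compatible with restriction and with compact induction from open subgroups.

\subsection{}
If $R^*$ is a graded-commutative $k$-algebra, $R^\bu$ denotes its even part if $\ell$ is odd, and $R^*$ itself if $\ell=2$. When it is finitely generated, a \emph{point} of $R^\bu$ is a maximal ideal, or equivalently a $k$-valued character. For an $R^\bu$-module $M$ and a point $x$, we write $M_x$ for the tensor product of $M$ with the completion of $R^\bu$ at $x$. This is an exact functor of $M$.

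An \emph{elementary} group is a finite elementary abelian $\ell$-group, possibly trivial. If $E$ is elementary, the set of points of $H^\bu(E)$ is $\Vv_E=E\otimes_{\mathbb F_\ell}k$. It is the disjoint union of the $\Vv_{E'}^+$ for $E'\subseteq E$. If $x\in\Vv_E^+$, a homomorphism $j$ from $E$ to an elementary group is determined by $j(x)$.

\subsection{}
If $\Gamma$ is unimodular, we let $\Gamma\times\Gamma$ act on $\Hh(\Gamma)=C_c^\infty(\Gamma,k)$ by left and right translations. The Bernstein centre $\Zz(\Gamma)$ is $\End_{\Gamma\times\Gamma}(\Hh(\Gamma))$. The representations of $G$ of depth $\leqslant r$ form a direct factor of $\Rep(G)$ with a finitely generated progenerator, and every finitely generated representation has bounded depth (\cite[II.5]{Vi}, \cite[Appendix A]{Da09}). Let $e_r\in\Zz(G)$ be the corresponding idempotent. We put $\Hh_r=e_r\Hh(G)$ and $\Zz_r=e_r\Zz(G)$. The representation $\Hh_r$ of $G\times G$ is finitely generated.

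\section{Preliminaries and the finiteness theorem}

\subsection{}\label{centre}
We shall use the following result, for $G$ and for $G\times G$.

\begin{fact}[{\cite[Theorems 1.1 and 1.2]{DHKM}}]\label{dhkm}
The $k$-algebra $\Zz_r$ is finitely generated. If $V$ is finitely generated of depth $\leqslant r$, then $V^U$ is a finitely generated $\Zz_r$-module for each compact open subgroup $U$.
\end{fact}

So the representations of depth $\leqslant r$ are the modules over an algebra which is finite over its finitely generated centre. In particular, every finitely generated representation has a resolution by finitely generated projectives.

If $E\subseteq G$ is elementary, its centralizer $C=C_G(E)$ is the group of $F$-points of a group with reductive identity component \cite{PY}. Let $C^0$ be the group of points of this component. The decomposition of $\Rep(C^0)$ by depth gives one of $\Rep(C)$. Since $C/C^0$ is finite, the preceding paragraph applies to $C$: the algebra in question is finite over the $C/C^0$-invariants of the centre for $C^0$.

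\begin{lemm}\label{blocks}
The blocks of $C$ of depth $\leqslant r$ correspond bijectively to the points of the centre of the category of representations of $C$ of depth $\leqslant r$.
\end{lemm}

\begin{proof}
Let $A$ be an algebra which is finite over its finitely generated centre $Z$. The $A$-modules of finite length decompose according to the maximal ideals of $Z$, and each such ideal $\mathfrak m$ occurs. A decomposition of the summand attached to $\mathfrak m$ would give compatible central idempotents in the $A/\mathfrak m^nA$, hence a non-trivial central idempotent in $A\otimes_Z\widehat Z_{\mathfrak m}$. But, by flatness, the centre of this algebra is the local ring $\widehat Z_{\mathfrak m}$.
\end{proof}

\subsection{}\label{coprime}
Let $K$ be a profinite group and $U$ an open normal pro-$p$-subgroup. By the Schur--Zassenhaus theorem, a homomorphism from an elementary group to $K/U$ lifts to $K$, uniquely up to conjugacy by $U$.

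Call a profinite group \emph{special} if it has the form $L=U\rtimes A$, with $U$ pro-$p$ and $A$ elementary. A closed subgroup of a special group is special. We have $H^*(L,V)=H^*(A,V^U)$, so that $H^*(L)=H^*(A)$. For all representations $V,W$ of $L$,
\begin{equation}\label{inj}
\res:\Ext^*_L(V,W)\to\Ext^*_A(V,W)\quad\text{is injective.}
\end{equation}
Indeed, by Shapiro's lemma this map is induced by $W\to C^\infty(L/A)\otimes W$, which is split by integration over $U$.

\begin{lemm}\label{perm}
Let a finite group $A$ act on a locally profinite, second countable space $Y$. Then $C_c^\infty(Y,k)$ is a direct sum of modules induced from stabilizers of points of $Y$.
\end{lemm}

\begin{proof}
Each $y\in Y$ has an $A$-stable compact open neighbourhood of the form $A\times_{A_y}Y'$. Cover $Y$ by a sequence of such sets, and remove from each of them the union of the preceding ones. This gives a partition of $Y$ into compact open sets of the same form.
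\end{proof}

\subsection{}
Let $\Xx$ be the extended building of $G$. We give it a $G$-invariant triangulation in which the stabilizer $G_\sigma$ of a simplex fixes it pointwise. It is locally finite, the groups $G_\sigma$ are compact and open, and there are finitely many orbits of simplices. The fixed set of a finite subgroup is a non-empty convex subcomplex.

Let $E\subseteq G$ be elementary. The $C_G(E)$-orbits of $E$-fixed simplices in $G\cdot\sigma$ correspond to the $G_\sigma$-conjugacy classes of those homomorphisms $E\to G_\sigma$ which are $G$-conjugate to the inclusion. By \ref{coprime} there are finitely many of them.

Until the end of \ref{quillenpar}, $\Gamma$ is the centralizer of an elementary subgroup of $G$, for instance $G$ itself. We have just seen that $\Gamma$ acts on a contractible complex of finite dimension $d$, with compact open stabilizers and finitely many orbits, and that the fixed sets of its finite subgroups are contractible. By \ref{coprime} again, $\Gamma$ has finitely many conjugacy classes of elementary subgroups.

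\subsection{}
Our reductions to elementary groups all rest on the following theorem.

\begin{fact}[Carlson \cite{Ca}]
The trivial $k$-representation of a finite group is a direct summand of a finite-dimensional representation which has a filtration by representations induced from elementary subgroups.
\end{fact}

\begin{prop}\label{devissage}
\begin{enumerate}
\item Every $V\in\Rep(\Gamma)$ lies in the thick subcategory generated by the $\ind_L^\Gamma(V|_L)$, for $L$ open and special.
\item Every finitely generated $V\in\Rep(G)$ lies in the thick subcategory generated by the $k[G/L]$, for $L$ open and special.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K$ be a compact open subgroup, and let $\tau$ be a finite-dimensional representation of $K$. Choose an open normal pro-$p$-subgroup $U$ acting trivially on $\tau$. Apply Carlson's theorem to $K/U$ and tensor with $\tau$. Since the only irreducible representation of an $\ell$-group is trivial, we find that $\tau$ lies in the thick subcategory generated by the $k[K/L]$ with $L$ special and containing $U$.

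The chain complex of the complex on which $\Gamma$ acts is a finite resolution of $k$ by finite sums of representations $k[\Gamma/\Gamma_\sigma]$. This proves (1) for $V=k$. The general case follows by tensoring with $V$.

For (2), consider the systems $(V_\sigma)_{\sigma\subset\Xx}$ of finite-dimensional subspaces of $V$ such that $V_{g\sigma}=gV_\sigma$, and $V_\sigma\subseteq V_{\sigma'}$ when $\sigma'$ is a face of $\sigma$. The resolution $C_*(\Xx)\otimes V$ of $V$ is the filtered union of the subcomplexes defined by these systems. As $V$ has a resolution by finitely generated projectives, $\Hom_{D(G)}(V,-)$ commutes with this union. So the identity of $V$ factors in $D(G)$ through one of these subcomplexes. Its terms are finite sums of representations $\ind_{G_\sigma}^GV_\sigma$, and we conclude by the first paragraph.
\end{proof}

\begin{coro}\label{nilp}
Let $f\in H^\bu(\Gamma)$ be homogeneous and let $V\in\Rep(\Gamma)$. Suppose that, for each elementary $A\subseteq\Gamma$, the restriction $V|_A$ is a direct sum of modules induced from subgroups on which $f$ restricts to $0$. Then a power of $f$ acts on $V$ as $0$.
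\end{coro}

\begin{proof}
The class $f$ acts as $0$ on each $V|_A$. By \eqref{inj} it acts as $0$ on $V|_L$ for $L$ special, hence on $\ind_L^\Gamma(V|_L)$. The objects on which $f$ acts nilpotently form a thick subcategory.
\end{proof}

\subsection{}\label{quillenpar}
Quillen's theorem holds for $\Gamma$, by the argument he gave for discrete groups.

\begin{prop}\label{quillen}
The algebra $H^*(\Gamma)$ is finitely generated, and $H^*(E)$ is finite over it for each elementary $E\subseteq\Gamma$. Every point of $H^\bu(\Gamma)$ is the image of some $x\in\Vv^+_E$, and the pair $(E,x)$ is unique up to conjugacy in $\Gamma$.
\end{prop}

\begin{proof}
Call a homomorphism an $F$-isomorphism if its kernel is nil and every element of the target has an $\ell^n$-th power in the image, for some $n$. Consider
\[
H^\bu(\Gamma)\longrightarrow\varprojlim_\sigma H^\bu(\Gamma_\sigma)\longrightarrow\varprojlim_\sigma\varprojlim_{E\subseteq\Gamma_\sigma}H^\bu(E)=\varprojlim_{E\subseteq\Gamma}H^\bu(E),
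\]
where the limits are taken for inclusions and conjugations. The last equality holds because the fixed set of $E$ is connected and non-empty. The first arrow is the edge map of the multiplicative spectral sequence of the action, which has $d+1$ columns, so it is an $F$-isomorphism. If $U$ is an open normal pro-$p$-subgroup of $\Gamma_\sigma$, then $\Gamma_\sigma$ and $\Gamma_\sigma/U$ have the same cohomology and, by \ref{coprime}, equivalent categories of elementary subgroups. By \cite[Theorem 7.1]{Qu} for these finitely many finite groups, the second arrow is an $F$-isomorphism too.

For $\chi\in\Hom(E,\mathbb F_\ell)$, let $y_\chi\in H^2(E)$ be its Bockstein. Let $N$ be the largest order of an elementary subgroup of $\Gamma$. The coefficients of the polynomials $\prod_\chi(T-y_\chi)^{N/|E|}$ define elements of the last limit. Lifting powers of them, we get a finitely generated graded subalgebra $R$ of $H^\bu(\Gamma)$ over which every $H^*(E)$ is finite. Thus $\Ext^*_\Gamma(k[\Gamma/L],k)=H^*(L)$ is finite over $R$ for $L$ special. By Proposition \ref{devissage}(1), so is $H^*(\Gamma)$.

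The last assertion follows formally from finiteness and from the $F$-isomorphism above, as in \cite[\S\S8--10]{Qu}.
\end{proof}

\subsection{}\label{action}
A $k$-valued Haar measure makes $\Hh_r$ an algebra, whose non-degenerate modules are the representations of depth $\leqslant r$. The algebra $\Zz_r^*$ is its Hochschild cohomology. It is therefore graded-commutative, and it acts on each $V=\Hh_r\otimes_{\Hh_r}V$ in the derived category. The two resulting actions on $\Ext^*_G(V,W)$ agree up to sign. The first projection of $G\times G$ gives a homomorphism $H^*(G)\to H^*(G\times G)\to\Zz_r^*$, through which $H^*(G)$ acts on $V$ in the usual way.

\begin{theo}\label{fg}
\begin{enumerate}
\item If $V$ and $W$ are finitely generated and $W$ has depth $\leqslant r$, then $\Ext_G^*(V,W)$ is finite over $\Zz_r\otimes H^\bu(G)$, hence over $\Zz_r^\bu$.
\item The algebra $\Zz_r^*$ is finite over $\Zz_r\otimes H^\bu(G\times G)$. In particular, it is finitely generated.
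\end{enumerate}
\end{theo}

\begin{proof}
The ring $\Zz_r\otimes H^\bu(G)$ is noetherian and acts through $W$. By Proposition \ref{devissage}(2), we may assume in (1) that $V=k[G/L]$ with $L=U\rtimes A$ special. Then $\Ext_G^*(V,W)=H^*(A,W^U)$, and $W^U$ is finite over $\Zz_r$ by Fact \ref{dhkm}. By Evens's theorem \cite{Ev}, this cohomology is finite over $\Zz_r\otimes H^*(A)$. We conclude by Proposition \ref{quillen}.

For (2), apply (1) to the group $G\times G$ and to $V=W=\Hh_r$. The centre $\Zz(G\times G)$ acts through $\End_{G\times G}(\Hh_r)=\Zz_r$.
\end{proof}

\section{Reduction to centralizers}

In this section, we fix an elementary subgroup $E$ of $G$ and a point $x\in\Vv_E^+$, and we put $C=C_G(E)$. We also write $x$ for the image of $x$ in the cohomology of any of our groups containing $E$.

\subsection{}
We begin with two lemmas.

\begin{lemm}\label{euler}
There is a homogeneous $f\in H^\bu(C)$, with $f(x)\neq0$, whose restriction to every elementary subgroup of $C$ not containing $E$ is $0$.
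\end{lemm}

\begin{proof}
The images of the $\Vv_A$, for these subgroups $A$, form finitely many closed cones. By Proposition \ref{quillen}, and because $E$ is central in $C$, none of them contains $x$. Take a homogeneous element vanishing on these cones and not at $x$. Its restrictions to the groups $A$ are nilpotent, so a power of it will do.
\end{proof}

\begin{lemm}\label{glauberman}
Let $L=U\rtimes A$ be an open special subgroup of $G$ with $E\subseteq A$, and let $X,W\in\Rep(L)$. Then restriction induces an isomorphism of $H^\bu(A)$-modules
\[
\Ext^*_L(X,W)_x\simeq\Ext^*_{C\cap L}(X,W)_x.
\]
\end{lemm}

\begin{proof}
We have $C\cap L=U^E\rtimes A$. Put $Y=L/(C\cap L)=U/U^E$. If the coset $uU^E$ is fixed by $E$, then $a\mapsto u^{-1}aua^{-1}$ is a homomorphism from $E$ to the pro-$p$-group $U^E$, so it is trivial. Hence the base point $y_0$ is the only point of $Y$ fixed by $E$.

By Shapiro's lemma, the restriction map is induced by $W\to C^\infty(Y)\otimes W$. The cokernel of this injection is $I\otimes W$, where $I=C^\infty(Y)/k$. As a representation of $A$, the space $I$ is isomorphic to $C_c^\infty(Y-\{y_0\})$. By Lemma \ref{perm}, $I\otimes W$ is a direct sum of modules induced from subgroups of $A$ not containing $E$.

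Let $f$ be as in Lemma \ref{euler}, and view $f|_A$ as a class on $L$. It acts as $0$ on $I\otimes W$ in $D(A)$, hence in $D(L)$ by \eqref{inj}. So it kills $\Ext_L^*(X,I\otimes W)$. As $f(x)\ne0$, the lemma follows.
\end{proof}

\subsection{}
In the next statement, the left-hand side is completed over $H^\bu(G)$ and the right-hand side over $H^\bu(C)$.

\begin{theo}\label{slice}
For all $V,W\in\Rep(G)$, restriction induces an isomorphism
\[
\Ext^*_G(V,W)_x\simeq\Ext^*_C(V,W)_x.
\]
\end{theo}

\begin{proof}
For a given $W$, the objects $V$ of $D(G)$ for which this map is bijective form a thick subcategory. By Proposition \ref{devissage}(1), we may assume that $V=\ind_L^GX$ with $L=U\rtimes A$ special. Since $H^\bu(A)$ is finite over $H^\bu(G)$, the left-hand side is
\begin{equation}\label{lhs}
\bigoplus_{y}\Ext^*_L(X,W)_y,
\end{equation}
where $y$ runs over the points of $\Vv_A$ which have the same image as $x$ in the points of $H^\bu(G)$. Let $J$ be the set of homomorphisms $j:E\to A$ given by conjugation by an element of $G$. By Proposition \ref{quillen}, the map $j\mapsto j(x)$ is a bijection from $J$ onto this set of points.

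By Mackey's formula,
\begin{equation}\label{rhs}
\Ext^*_C(V,W)=\prod_{g\in C\backslash G/L}\Ext^*_{C\cap gLg^{-1}}({}^gX,W).
\end{equation}
Let $f$ be as in Lemma \ref{euler}. If $E\not\subseteq gLg^{-1}$, then $f$ restricts to $0$ on the special group $C\cap gLg^{-1}$. So $f$ kills the product of all the factors of this kind, which therefore disappears on completion.

The other double cosets correspond to the $L$-conjugacy classes of homomorphisms $E\to L$ given by conjugation in $G$. By \ref{coprime}, and because $A$ is abelian, these classes correspond bijectively to the elements of $J$. Let $j\in J$, say $j(a)=g^{-1}ag$, so that $E\subseteq gAg^{-1}$. As $E$ is central in $C$, Proposition \ref{quillen} shows that $x$ is the only point of $\Vv_{gAg^{-1}}$ having the same image as $x$ in the points of $H^\bu(C)$. The completion of the $g$-th factor of \eqref{rhs} over $H^\bu(C)$ is thus its completion over $H^\bu(gAg^{-1})$ at $x$.

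The map from \eqref{lhs} to this completed factor is conjugation by $g$ followed by restriction, so it is linear over $H^\bu(A)$. It therefore vanishes on the summands with $y\neq j(x)$. On the summand $y=j(x)$, it is bijective by Lemma \ref{glauberman} applied to $gLg^{-1}$. This proves the theorem.
\end{proof}

\section{The spectrum of the derived centre}

\subsection{}\label{brauer}
Let $\Gamma$ be $G$ or the centralizer of an elementary subgroup of $G$. Let $E\subseteq\Gamma$ be elementary, and put $C=C_\Gamma(E)$. We embed $E$ diagonally in $\Gamma\times\Gamma$. It acts on $\Gamma$ by conjugation with fixed set $C$, and its centralizer in $\Gamma\times\Gamma$ is $C\times C$. Restriction of functions gives an exact sequence of representations of $C\times C$:
\begin{equation}\label{seq}
0\to C_c^\infty(\Gamma-C)\to\Hh(\Gamma)\xrightarrow{\ \rho\ }\Hh(C)\to0.
\end{equation}
By a \emph{transfer} we mean a sum of corestrictions from proper subgroups.

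\begin{lemm}\label{transfer}
The map $\rho_*:H^*(E,\Hh(\Gamma))\to H^*(E)\otimes\Hh(C)$ is surjective, and its kernel is the set of transfers.
\end{lemm}

\begin{proof}
Every compact open subset of $C$ is the trace of an $E$-stable compact open subset of $\Gamma$. As $E$ acts trivially on $\Hh(C)$, the sequence \eqref{seq} splits over $E$. By Lemma \ref{perm}, all classes in $H^*(E,C_c^\infty(\Gamma-C))$ are transfers. Conversely, let $E'$ be a proper subgroup of $E$. The corestriction $H^*(E')\to H^*(E)$ is $0$, since the restriction is surjective and $\ell$ divides the index. So $\rho_*$ kills the transfers.
\end{proof}

Let $z\in\Ext^n_{C\times C}(\Hh(\Gamma),\Hh(\Gamma))$, with $n$ even if $\ell$ is odd. It acts on $H^*(E,\Hh(\Gamma))$. This action preserves the transfers and commutes with $H^*(E)$. It also commutes with $C\times C$, in which $E$ is central. By Lemma \ref{transfer}, there is a unique $\beta_E(z)\in H^n(E)\otimes\Zz(C)$ such that
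\begin{equation}\label{beta}
\rho_*(z\cdot a)=\beta_E(z)\,\rho_*(a),\qquad a\in H^*(E,\Hh(\Gamma)).
\end{equation}
The map $\beta_E$ is a ring homomorphism, compatible with conjugation in $\Gamma$. It sends a class $h\in H^\bu(C\times C)$ to $h|_E\otimes1$. In degree $0$, it gives the \emph{Brauer homomorphism}
\[
\Br_E:\Zz(\Gamma)\to\Zz(C).
\]

Now take $\Gamma=G$ and put $\Zz_r(E)=\Br_E(e_r)\Zz(C)$. Since $\Hh_r$ is a direct summand of $\Hh(G)$, we obtain by restriction from $G\times G$ to $C\times C$ a homomorphism
\[
\beta_E:\Zz^\bu_r\to H^\bu(E)\otimes\Zz_r(E).
\]
For $x\in\Vv_E$, let $\beta_{E,x}:\Zz_r^\bu\to\Zz_r(E)$ be its composite with evaluation at $x$.

\begin{lemm}\label{trans}
Let $E'\subseteq E$ and $x\in\Vv_{E'}$. Put $C'=C_G(E')$, and let $\Br:\Zz(C')\to\Zz(C)$ be the Brauer homomorphism of $C'$ relative to $E$. Then $\beta_{E,x}=\Br\circ\beta_{E',x}$.
\end{lemm}

\begin{proof}
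Let $z\in\Zz^\bu_r$ and $a\in\Hh(G)^E$. We compute in two ways the image of $\res_{E'}(z\cdot a)=z\cdot\res_{E'}a$ in $H^*(E')\otimes\Hh(C)$. By \eqref{beta} for $E$, it is $(\res_{E'}\beta_E(z))\,a|_C$. By \eqref{beta} for $E'$, it is the restriction to $C$ of $\beta_{E'}(z)\,a|_{C'}$. As $a|_{C'}$ is $E$-invariant, this is $\Br(\beta_{E'}(z))\,a|_C$. Every element of $\Hh(C)$ has the form $a|_C$, whence the result.
\end{proof}

\subsection{}
The Brauer homomorphism is not surjective in general. The next proposition shows that the classes of positive degree make up for this.

\begin{prop}\label{surj}
For $x\in\Vv_E^+$, the homomorphism $\beta_{E,x}:\Zz_r^\bu\to\Zz_r(E)$ is surjective. Moreover, $\Zz_r(E)$ is finite over $\Zz_r$.
\end{prop}

\begin{proof}
We apply Section 4 to the group $G\times G$, its diagonal subgroup $E$ and the point $x$. Let $f\in H^\bu(C\times C)$ be given by Lemma \ref{euler}. No point of $G-C$ is fixed by $E$. By Lemma \ref{perm} and Corollary \ref{nilp}, we may replace $f$ by a power and assume that it acts as $0$ on $C_c^\infty(G-C)$. Then $f$ kills the connecting morphism of \eqref{seq}. So there is a morphism $s:\Hh(C)\to\Hh(G)[\deg f]$ in $D(C\times C)$ with $\rho\circ s=f$.

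Let $\zeta\in\Zz_r(E)$ and put $z=s\circ\zeta\circ\rho$. We have $\rho\circ z=f\zeta\circ\rho$, so $\beta_E(z)=f|_E\otimes\zeta$ by \eqref{beta}. The element $e_rze_r$ lies in $\mathfrak A=\Ext^\bu_{C\times C}(\Hh_r,\Hh_r)$, and its image under $\beta_{E,x}$ is $f(x)\zeta$. Hence $\beta_{E,x}:\mathfrak A\to\Zz_r(E)$ is surjective.

This map is linear over $H^\bu(C\times C)$, acting on the target by evaluation at $x$. It therefore extends to the completion $\mathfrak A_x$. By Theorem \ref{slice}, the map $(\Zz_r^\bu)_x\to\mathfrak A_x$ is bijective. So $\beta_{E,x}$ induces a surjection
\[
\Zz_r^\bu/\mathfrak m_x\Zz_r^\bu\to\Zz_r(E),
\]
where $\mathfrak m_x$ is the maximal ideal of $H^\bu(G\times G)$ defined by $x$. The left-hand side is finite over $\Zz_r$ by Theorem \ref{fg}(2).
\end{proof}

In particular $\Zz_r(E)$ is noetherian, so $\Br_E(e_r)$ cuts out a direct factor of $\Rep(C)$ of bounded depth. By Lemma \ref{blocks}, the points of $\Zz_r(E)$ are the blocks of $C$ in this factor.

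Every block of $C$ occurs for $r$ large. Indeed, let $U$ be an open pro-$p$-subgroup of $G$ normalized by $E$. For $r$ large, $e_r$ fixes the characteristic function of $U$, so $\Br_E(e_r)$ fixes that of $U\cap C$.

We define the \emph{Brauer transfer} of a block $c$ of $C$ to be the block of $G$ with character $c\circ\Br_E$. Up to conjugacy, a block of $G$ has finitely many Brauer pairs.

\subsection{}
We next show that the $\beta_E$ detect all elements which are not nilpotent.

\begin{prop}\label{detect}
Let $z\in\Zz_r^\bu$ be homogeneous. If $\beta_E(z)=0$ for all elementary $E\subseteq G$, then $z$ is nilpotent.
\end{prop}

\begin{proof}
Let $A\subseteq G\times G$ be elementary. We claim that $z\cdot H^*(A,\Hh(G))$ consists of transfers. If $A$ fixes no point of $G$, all classes are transfers by Lemma \ref{perm}. If it fixes a point, it is conjugate to a diagonal subgroup $E$, and the claim follows from \eqref{beta} and Lemma \ref{transfer}.

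The action of $z$ commutes with corestriction. By induction on $n$, we deduce that $z^{n+1}$ kills $H^*(A,\Hh(G))$ if $A$ has rank $\leqslant n$. By \eqref{inj}, a power of $z$ kills $H^*(L,\Hh_r)$ for every open special $L\subseteq G\times G$. The objects $X$ of $D(G\times G)$ such that a power of $z$ kills $\Ext^*(X,\Hh_r)$ form a thick subcategory. By Proposition \ref{devissage}(2), it contains $\Hh_r$. Thus a power of $z$ kills the identity of $\Hh_r$.
\end{proof}

\subsection{}
For $r\leqslant r'$, the algebra $\Zz_r^\bu$ is a direct factor of $\Zz_{r'}^\bu$, and $\mathcal S(G)$ is the union of the sets of points of these algebras. A block $c$ of $C_G(E)$ and a vector $x\in\Vv_E$ define the point $c\circ\beta_{E,x}$ of $\mathcal S(G)$.

\begin{theo}\label{main}
The map $(E,c,x)\mapsto c\circ\beta_{E,x}$ induces a bijection from the set of $G$-conjugacy classes of triples with $x\in\Vv_E^+$ onto $\mathcal S(G)$. The restriction of $c\circ\beta_{E,x}$ to $\Zz(G)$ is the Brauer transfer of $c$.
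\end{theo}

\begin{proof}
The last assertion holds by definition. Let $E$ run over representatives of the conjugacy classes of elementary subgroups, and consider
\[
\Zz_r^\bu\longrightarrow\prod_EH^\bu(E)\otimes\Zz_r(E).
\]
This homomorphism is finite by Propositions \ref{quillen} and \ref{surj}, and its kernel is nil by Proposition \ref{detect}. So every point of $\Zz_r^\bu$ has the form $c\circ\beta_{E,x}$ with $x\in\Vv_E$. Let $E'\subseteq E$ be such that $x\in\Vv^+_{E'}$. By Lemma \ref{trans}, this point is $c'\circ\beta_{E',x}$, where $c'=c\circ\Br$. This proves surjectivity.

Suppose that $(E,c,x)$ and $(E',c',x')$ define the same point, with $x\in\Vv_E^+$ and $x'\in\Vv^+_{E'}$. Pulling back along $H^\bu(G)\to\Zz^\bu_r$, we see that $x$ and $x'$ define the same point of $H^\bu(G)$. By Proposition \ref{quillen}, we may assume after conjugation that $E=E'$ and $x=x'$. Then $c=c'$, because $\beta_{E,x}$ is surjective.
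\end{proof}

\section{Growth of extensions and regular blocks}

\subsection{}
Let $V$ and $W$ have finite length and depth $\leqslant r$. By Theorem \ref{fg}, $\Ext^*_G(V,W)$ is a finitely generated graded $\Zz_r^\bu$-module, killed by an ideal of finite codimension of $\Zz_r$. By the Hilbert--Serre theorem, its Poincar\'e series is rational, and the order of its pole at $t=1$ is the dimension of its support. We call this integer its \emph{growth}.

Let $\supp V\subseteq\mathcal S(G)$ be the support of $\Ext^*_G(V,V)$, and put $\cx V=\dim\supp V$. The support of $\Ext_G^*(X,V)$ is contained in $\supp V$ for any $X$, and so is that of $\Ext^*_G(V,W)$. If $V$ lies in the thick subcategory generated by representations $V_i$ of finite length, then $\cx V\leqslant\max_i\cx V_i$.

\begin{prop}\label{cx}
Let $V$ be a representation of $G$ of finite length.
\begin{enumerate}
\item The integer $\cx V$ is the largest growth of $H^*(A,V^U)$, for $U\rtimes A$ an open special subgroup.
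\item We have $\cx V=0$ if and only if $V$ has finite projective dimension.
\item If $P=MN$ is a parabolic subgroup and $\sigma\in\rep(M)$, then $\cx i_P\sigma=\cx\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $L=U\rtimes A$, we have $H^*(A,V^U)=\Ext^*_G(k[G/L],V)$. This is a finitely generated module with support in $\supp V$. The opposite inequality follows from Proposition \ref{devissage}(2).

(2) Suppose that $\cx V=0$. By (1), each $V^U$ is free over $A$. So $V$ is projective over each elementary subgroup, hence over each open special subgroup by \eqref{inj}. By Proposition \ref{devissage}(1), it has finite projective dimension. The converse is clear.

(3) Put $V=i_P\sigma$. We have $\Ext^*_G(V,V)=\Ext^*_M(r_PV,\sigma)$, and $r_PV$ has finite length. So $\cx V\leqslant\cx\sigma$. Conversely, let $A\subseteq M$ be elementary, and let $\bar N_0$ be an $A$-stable compact open subgroup of the unipotent radical opposite to $N$. To $v\in\sigma$, attach the function supported on $P\bar N_0$ which is equal to $v$ on $\bar N_0$. This is an $A$-equivariant section of evaluation at $1$. Hence every finite-dimensional direct summand of $\sigma|_A$ is a direct summand of some $V^U$, and we conclude by (1).
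\end{proof}

\subsection{}
Let $b$ be a block of $G$ of depth $\leqslant r$, and let $\mathcal S_b$ be the set of points of $\mathcal S(G)$ above $b$.

\begin{theo}\label{growth}
The set $\mathcal S_b$ is the union of the $\supp\pi$, for $\pi$ irreducible in $b$. The largest complexity of a representation in $b$ is the largest rank of a group $E$ occurring in a Brauer pair of $b$.
\end{theo}

\begin{proof}
Clearly $\supp\pi\subseteq\mathcal S_b$. Choose generators of the maximal ideal $\mathfrak m_b$ of $\Zz_r$, and let $\mathcal K$ be the corresponding Koszul complex on $\Hh_r$. It is obtained by taking successive cones of these generators. By the long exact sequences and Nakayama's lemma, the support of the finitely generated $\Zz_r^\bu$-module $\Ext^*_{G\times G}(\Hh_r,\mathcal K)$ contains $\mathcal S_b$.

The cohomology of $\mathcal K$ is finitely generated and killed by $\mathfrak m_b$. By Fact \ref{dhkm} it is admissible, hence of finite length. Its irreducible subquotients have the form $\pi\otimes\pi'^\vee$ with $\pi,\pi'$ in $b$. The adjunction between tensor product and $\Hom_k$ gives an isomorphism of $\Zz_r^\bu$-modules
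\[
\Ext^*_{G\times G}(\Hh_r,\pi\otimes\pi'^\vee)\simeq\Ext^*_G(\pi',\pi),
\]
and the support of the right-hand side is contained in $\supp\pi$. This proves the first assertion.

By Theorem \ref{main}, $\mathcal S_b$ is the union of the images of the finite morphisms $\Vv_E\to\mathcal S_b$, $x\mapsto c\circ\beta_{E,x}$, attached to the Brauer pairs $(E,c)$ of $b$. There are finitely many such pairs up to conjugacy, whence the second assertion.
\end{proof}

\begin{rema}\label{sl2}
The maximal Brauer pairs of a block of a finite group are conjugate \cite{AB}. This fails here. For the trivial representation, the composite $H^\bu(G)\to\Zz_r^\bu\to\Ext^\bu_G(k,k)$ is the identity. So every elementary subgroup occurs in a Brauer pair of the principal block. Now let $G=\mathrm{SL}_2(F)$, and let $\ell$ be an odd prime dividing $q+1$. The non-trivial elementary subgroups have order $\ell$, and each of them fixes a single vertex of the tree. Both types of vertices occur, so these subgroups are not all conjugate.
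\end{rema}

\subsection{}
Call $b$ \emph{regular} if $(1,b)$ is its only Brauer pair. By Lemma \ref{trans}, this means that $b$ is not the transfer of a block of the centralizer of an element of order $\ell$. To describe the regular blocks, we need two lemmas. The first one is an argument of Bernstein. For a reductive group $M$, let $M^1$ be the subgroup generated by its compact subgroups. It is open and normal, its centre is compact, and $M/M^1$ is a lattice.

\begin{lemm}\label{scalar}
Let $(M,\sigma)$ be a cuspidal pair of $G$. The centre $\Zz(G)$ acts on $i_P\sigma$ by a character, which does not depend on the parabolic subgroup $P$ with Levi factor $M$.
\end{lemm}

\begin{proof}
Let $K$ be the field of fractions of $R=k[M/M^1]$. Let $\sigma_R$ and $\sigma_K$ be the twists of $\sigma$ by the tautological character. By the geometric lemma, $r_{P'}i_P\sigma_K$ is filtered by the conjugates of $\sigma_K$ under $N_G(M)/M$. These have distinct central characters. So $\Hom_{KG}(i_P\sigma_K,i_{P'}\sigma_K)$ has dimension $1$ for all $P$, $P'$. Hence $\Zz(G)$ acts on all the $i_P\sigma_K$ by the same character. This character has values in $R$, since it preserves the free $R$-module $i_P\sigma_R$. Now specialize at the trivial character.
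\end{proof}

\begin{lemm}\label{cusp}
Let $\sigma$ be an irreducible cuspidal representation of $G$ of finite projective dimension. Then $\sigma$ is the only irreducible representation in its block. In particular, it is supercuspidal.
\end{lemm}

\begin{proof}
The restriction of $\sigma$ to $\Gamma=G^1$ is finitely generated. Let $n$ be its projective dimension, which is finite, and suppose that $n\geqslant1$. Applying the exact and faithful functor $\ind_\Gamma^G$, we see that finitely generated representations of $\Gamma$ are noetherian. So there is a resolution
\[
0\to Q_n\to Q_{n-1}\to\dots\to Q_0\to\sigma\to0
\]
by finitely generated projective representations of $\Gamma$. Put $Q^*=\Hom_\Gamma(Q,\Hh(\Gamma))$. The representation
\[
W=\Ext^n_\Gamma(\sigma,\Hh(\Gamma))=\operatorname{coker}(Q^*_{n-1}\to Q_n^*)
\]
is finitely generated. It is non-zero, since otherwise $Q_n\to Q_{n-1}$ would split.

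Let $N$ be the unipotent radical of a proper parabolic subgroup. The functor of $N$-coinvariants is exact, so $W_N=\Ext^n_\Gamma(\sigma,C_c^\infty(\Gamma/N))$. The representation $C_c^\infty(\Gamma/N)$ is parabolically induced and $\sigma_N=0$. Thus $W_N=0$ by Frobenius reciprocity. It follows that $W$ has an irreducible quotient whose proper Jacquet modules are $0$. Such a representation is admissible and has compactly supported coefficients \cite[II.2.7]{Vi}. Write it $\tau^\vee$.

For $Q$ finitely generated and projective, the coefficients of $\tau$ give natural isomorphisms
\[
\Hom_\Gamma(Q^*,\tau^\vee)\simeq\tau^\vee\otimes_{\Hh(\Gamma)}Q\simeq\Hom_\Gamma(\tau,Q).
\]
Indeed, for $Q=k[\Gamma/U]$ with $U$ pro-$p$, the three spaces are $(\tau^\vee)^U$. Hence $\Hom_\Gamma(W,\tau^\vee)$ is the kernel of $\Hom_\Gamma(\tau,Q_n)\to\Hom_\Gamma(\tau,Q_{n-1})$, which is $0$. This is a contradiction. So $\sigma$ is projective over $\Gamma$.

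Let $\pi$ be an irreducible representation of $G$. We obtain
\[
\Ext^*_G(\sigma,\pi)=H^*(G/\Gamma,\Hom_\Gamma(\sigma,\pi)).
\]
The cohomology of a lattice in a finite-dimensional module vanishes unless this module has non-zero invariants. So $\Ext_G^*(\sigma,\pi)=0$ unless $\pi\simeq\sigma$. The same applies to $\sigma^\vee$, which has the same complexity as $\sigma$. So $\Ext_G^*(\pi,\sigma)=0$ unless $\pi\simeq\sigma$.

Finally, if $\sigma$ were a subquotient of a representation induced from an irreducible representation of a proper Levi subgroup, it would now be a subrepresentation of it. This is impossible, as $\sigma$ is cuspidal.
\end{proof}

\subsection{}
We can now extend the classical description of blocks to the regular ones.

\begin{theo}\label{regular}
A block $b$ of $G$ is regular if and only if all its representations have finite projective dimension. In that case, there is a supercuspidal pair $(M,\sigma)$ such that the irreducible representations in $b$ are those with cuspidal support $(M,\sigma)$, and they have no other supercuspidal support.
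\end{theo}

\begin{proof}
The equivalence follows from Theorem \ref{growth} and Proposition \ref{cx}(2). Suppose that $b$ is regular. Let $(M,\sigma)$ be the cuspidal support of an irreducible representation in $b$. By Lemma \ref{scalar}, all the $i_P\sigma$ lie in $b$. By Proposition \ref{cx}(3), we have $\cx\sigma=0$. By Lemma \ref{cusp}, $\sigma$ is supercuspidal and is alone in its block. This holds for each cuspidal support occurring in $b$.

Let $\pi'$ be an irreducible subquotient of $i_P\sigma$, with cuspidal support $(M',\sigma')$. Then $\sigma'$ is a subquotient of some $r_{P'}i_P\sigma$. By the geometric lemma, it is a subquotient of a representation of $M'$ induced from a conjugate of $(M,\sigma)$. As $\sigma'$ is supercuspidal, the two pairs are conjugate.

We now argue as in \cite[\S6]{DS}. Let $\pi\subseteq i_P\sigma$ be irreducible, and let $\pi'$ be irreducible with $\Ext^1_G(\pi',\pi)\neq0$. Then either $\pi'$ embeds in $i_P\sigma/\pi$, or
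\[
\Ext^1_G(\pi',i_P\sigma)=\Ext^1_M(r_P\pi',\sigma)\ne0.
\]
In the second case $\sigma$ is a subquotient of $r_P\pi'$, hence a quotient of it, because $\sigma$ is alone in its block. In both cases, $\pi'$ has cuspidal support $(M,\sigma)$. So there is no non-split extension between irreducible representations of $b$ with different cuspidal supports. As $b$ is a block, only one support occurs.

Finally, let $(M'',\sigma'')$ be a supercuspidal support of a representation in $b$. By Lemma \ref{scalar}, $i_{P''}\sigma''$ lies in $b$. Its irreducible subrepresentations have cuspidal support $(M'',\sigma'')$, so this pair is conjugate to $(M,\sigma)$.
\end{proof}

\section{The case of the inner forms of $\GL_n$}

\subsection{}\label{cycles}
Let $D$ be a central division algebra over $F$, and let $\nu$ be the absolute value of the reduced norm. To a supercuspidal representation $\rho$ of a group $\GL_m(D)$ are attached an integer $s(\rho)$ and a power $q(\rho)$ of $q$, as in \cite[\S3]{DS}. Put $\nu_\rho=\nu^{s(\rho)}$, and let $o(\rho)$ be the order of $q(\rho)$ modulo $\ell$. It is the smallest $i\geqslant1$ such that $\rho\nu_\rho^i\simeq\rho$. The \emph{cycle} of $\rho$ is the formal sum
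\[
\rho+\rho\nu_\rho+\dots+\rho\nu_\rho^{o(\rho)-1}.
\]
The \emph{weight} of a supercuspidal support is the largest number of cycles, repetitions being allowed, whose sum it contains.

\begin{fact}[{\cite[\S\S6--7]{DS}}]\label{ds}
Two irreducible representations of $\GL_m(D)$ are in the same block if and only if their supercuspidal supports differ by twisting terms $\rho$ with $o(\rho)=1$ by powers of $\nu$. If $\rho$ is supercuspidal and $o(\rho)=1$, the summand of the category of smooth representations defined by its inertial class is equivalent to the principal summand for $D'^\times$, where $D'$ is a local division algebra with an element of order $\ell$.
\end{fact}

In particular, all the supports in a block $b$ have the same weight $w(b)$. A \emph{segment} of length $a$ is a sequence $\Delta=(\rho,\rho\nu_\rho,\dots,\rho\nu_\rho^{a-1})$ with $\rho$ supercuspidal.

\begin{fact}[{\cite[\S\S6--9]{MS}}]\label{ms}
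\begin{enumerate}
\item If $o(\rho)>1$, there is a cuspidal representation whose supercuspidal support is the cycle of $\rho$.
\item To each segment $\Delta$ is attached an irreducible representation $Z(\Delta)$ with supercuspidal support $\Delta$. The irreducible representations $Z(\mathfrak m)$ with a given supercuspidal support are indexed by the ways $\mathfrak m=\Delta_1+\dots+\Delta_t$ of writing it as a sum of segments. There is a partial order on these such that $Z(\mathfrak m)$ occurs once in $I(\mathfrak m)=Z(\Delta_1)\times\dots\times Z(\Delta_t)$, the other irreducible subquotients having smaller indices.
\end{enumerate}
\end{fact}

\subsection{}
We first bound the complexity on an inertial class.

\begin{lemm}\label{bound}
Let $V$ be an irreducible representation whose supercuspidal support consists of $a$ unramified twists of $\rho$. Then $\cx V\leqslant\lfloor a/o(\rho)\rfloor$.
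\end{lemm}

\begin{proof}
By Chinello \cite[Theorems 5.10 and 5.15]{Ch} (see also \cite[\S5]{DS}), the summand of the category of smooth representations containing $V$ is equivalent to the one attached to $a$ copies of a supercuspidal representation $\rho_0$ of depth $0$ of a group $\GL_f(D_0)$. Here $q(\rho)=Q^f$, where $Q$ is the order of the residue field of $D_0$. Complexity is invariant under such an equivalence. So we may assume that $\rho=\rho_0$ and $G=\GL_{fa}(D_0)$.

For a facet $\sigma$ of the reduced building, let $N_\sigma$ be its stabilizer, $K_\sigma$ its parahoric subgroup, and $U_\sigma$ the pro-$p$-radical of $K_\sigma$. The representation $V$ has a finite resolution by sums of representations $\ind_{N_\sigma}^G(V^{U_\sigma})$, twisted by orientation characters \cite{SS,MSo}. The group $N_\sigma/K_\sigma$ is infinite cyclic. So $\cx V$ is at most the largest complexity of $V^{U_\sigma}$ as a representation of the finite group $K_\sigma/U_\sigma$, which is a Levi subgroup of $\GL_{fa}(\mathbb F_Q)$.

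The representation $\rho_0$ is built from a supercuspidal representation $\alpha$ of $\GL_f(\mathbb F_Q)$. By the compatibility of parahoric restriction with parabolic induction, the supercuspidal support of each irreducible subquotient of $V^{U_\sigma}$ consists of $a$ Galois conjugates of $\alpha$. Such a subquotient therefore lies in the series of a semisimple $\ell'$-element all of whose eigenvalues have degree $f$ over $\mathbb F_Q$. The centralizer of this element in $K_\sigma/U_\sigma$ is a product $\prod_j\GL_{a_j}(\mathbb F_{Q^f})$ with $\sum_j a_j=a$. By \cite{BR}, the series is Morita equivalent to a sum of blocks of this product. The complexity of its modules is thus at most the $\ell$-rank of the product, which is $\sum_j\lfloor a_j/o(\rho)\rfloor\leqslant\lfloor a/o(\rho)\rfloor$.
\end{proof}

\begin{theo}\label{weight}
The largest complexity of a representation in a block $b$ of $\GL_m(D)$ is $w(b)$. This is also the dimension of $\mathcal S_b$, and the largest rank of a Brauer pair of $b$.
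\end{theo}

\begin{proof}
By the K\"unneth formula and Proposition \ref{cx}(3), we have
\begin{equation}\label{add}
\cx(V_1\times\dots\times V_t)=\cx V_1+\dots+\cx V_t.
\end{equation}
A segment of length $a$ contains $\lfloor a/o(\rho)\rfloor$ disjoint cycles. By Lemma \ref{bound} and \eqref{add}, we get $\cx I(\mathfrak m)\leqslant w(b)$ whenever $I(\mathfrak m)$ lies in $b$. By Fact \ref{ms}(2) and induction on $\mathfrak m$, each $Z(\mathfrak m)$ in $b$ lies in the thick subcategory generated by these representations. So all representations in $b$ have complexity $\leqslant w(b)$.

Conversely, each cycle is the support of a cuspidal representation of complexity $\geqslant1$. If $o(\rho)>1$, take the representation of Fact \ref{ms}(1). It is not supercuspidal, so its complexity is non-zero by Lemma \ref{cusp}. If $o(\rho)=1$, take $\rho$ itself. By Fact \ref{ds}, it has the complexity of an unramified character of $D'^\times$, which is non-zero by Proposition \ref{cx}(1). Now write a support in $b$ as a sum of $w(b)$ cycles and some remaining terms. The product of the corresponding cuspidal representations lies in $b$, and its complexity is at least $w(b)$ by \eqref{add}.

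The last assertion follows from Theorem \ref{growth}.
\end{proof}

\subsection{}
Finally, let $G=\GL_n(F)$, and view $\nu$ as a character of the Weil group $W_F$. As in \cite{KM}, a \emph{Deligne representation} is a pair $(\Phi,N)$, where $\Phi$ is a finite-dimensional semisimple smooth $k$-representation of $W_F$, and $N$ is an endomorphism such that $\Phi(w)N\Phi(w)^{-1}=\nu(w)N$. We do not ask that $N$ be nilpotent.

\begin{coro}\label{deligne}
The set $\mathcal S(\GL_n(F))$ is in bijection with the set of isomorphism classes of semisimple Deligne representations of dimension $n$.
\end{coro}

\begin{proof}
Let $e$ be the order of $q$ modulo $\ell$, and put $F'=F(\mu_\ell)$. Fix an isomorphism $\mu_\ell\simeq\mathbb F_\ell$ and a set $T$ of representatives of $k^\times/q^{\mathbb Z}$.

Let $E\subseteq G$ be elementary and let $x\in\Vv_E^+$. Each non-trivial isotypic component of $F^n$ under $E$ is an $F'$-vector space on which $E$ acts by a character $\chi:E\to\mu_\ell$. We normalize $\chi$ in its Galois orbit by asking that $t=\chi(x)$ lie in $T$. Distinct components give distinct values of $t$. Let $n_t$ be the dimension over $F'$ of the component attached to $t$, and let $n_0$ be the dimension of the fixed space. Then $n_0+e\sum_tn_t=n$.

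Conversely, such a family of integers determines $(E,x)$ up to conjugacy: $E$ is the smallest subgroup of $\prod_{n_t\ne0}\mu_\ell$ such that $\Vv_E$ contains the vector $x=(t)_t$. The centralizer of $E$ is $\GL_{n_0}(F)\times\prod_t\GL_{n_t}(F')$. The blocks of a split general linear group are its supercuspidal supports \cite[\S6]{DS}, and these correspond to semisimple representations of the Weil group \cite{Vi01}. By Theorem \ref{main}, $\mathcal S(G)$ is thus the set of families $(\Phi_0,(\Phi_t)_{t\in T})$, where $\Phi_0$ is a semisimple representation of $W_F$, each $\Phi_t$ is a semisimple representation of $W_{F'}$, and $\dim\Phi_0+e\sum_t\dim\Phi_t=n$.

On a simple Deligne representation, either $N=0$, or $N^e$ is a non-zero scalar. In the second case $N$ is diagonalizable, since $e$ is prime to $\ell$, and the representation is induced from any eigenspace, which is an irreducible representation of $W_{F'}$. So semisimple Deligne representations are classified by the same families, $\Phi_t$ being the $t$-eigenspace of $N$.
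\end{proof}

\begin{rema}
Let $b$ be the block attached to $\Phi$. The operators $N$ on $\Phi$ form a product of spaces of representations of cyclic quivers, and the quotient of this space by $\operatorname{Aut}(\Phi)$ has dimension $w(b)$. By Theorem \ref{weight}, this is the dimension of $\mathcal S_b$. This suggests that, up to normalization, the map from $\mathcal S(G)$ to the set of blocks is $(\Phi,N)\mapsto\Phi$. We do not prove this.
\end{rema}

\end{document}
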